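\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\renewcommand{\hat}{\widehat}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[On the exactness of the Poincar\'e algorithm]{On the exactness of the Poincar\'e algorithm in all even dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we study the Poincar\'e algorithm, which sorts the coordinates of a positive vector and replaces them by their successive differences. Nogueira conjectured in 1995 that it is ergodic in every even dimension. Our first main result is that in all these dimensions it is even exact. The second is that in even dimensions at least six its projectivisation is totally dissipative. The proofs extend the transfer operator approach to sum-level sets of continued fractions from the Farey map to a system of interacting Euclidean algorithms. We finish by deducing that the algorithm is ergodic if and only if the dimension is even.
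\end{abstract}
\maketitle

\section{Introduction and statement of results}

\noindent The subject of this paper is Poincar\'e's generalisation of the Euclidean algorithm. This is the map of $\R_+^n$ given, almost everywhere, by
\[
P(x):=\bigl(x_{(1)},\,x_{(2)}-x_{(1)},\ldots,x_{(n)}-x_{(n-1)}\bigr),
\]
where $x_{(1)}\le\dots\le x_{(n)}$ are the coordinates of $x$ in increasing order. Its radial projection $T$ to the unit simplex is the Daniels--Parry map \cite{Dan,Par}, which for $n=2$ is a version of the Farey map.

Nogueira \cite{Nog} showed that $P$ is ergodic with respect to Lebesgue measure for $n=2$, but not for $n=3$. He conjectured that $P$ is ergodic precisely when $n$ is even (see \cite[Section 6.2]{CN}). Miernowski and Nogueira \cite{MN} later proved exactness for $n=2$. The general ergodicity criteria of Chaika and Nogueira \cite{CN} and of Fougeron \cite{Fou} cover many classical algorithms but not this one, and Mercat \cite[Section 6.5]{Mer} lists already the case $n=4$ as open. Our first main result treats all even dimensions.

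\begin{thm}\label{thm1}
For every even $n$, the map $P$ is exact with respect to Lebesgue measure. In particular, it is ergodic.
\end{thm}

The usual proofs of ergodicity for such algorithms rest on infinitely many returns to a region of bounded distortion. Our second theorem shows that recurrence fails here.

\begin{thm}\label{thm2}
For every even $n\ge6$, the map $T$ is exact and totally dissipative. In particular, almost every orbit tends to the boundary of the simplex.
\end{thm}

One of the estimates for even dimensions also disposes of the odd ones in a few lines, so that we obtain the conjecture as originally stated.

\begin{cor}\label{cor}
The map $P$ is ergodic if and only if $n$ is even.
\end{cor}

We start from the work of Kesseb\"ohmer and Stratmann \cite{KS} on the sum-level sets $\mathcal C_t$, which consist of the numbers for which some initial sum of continued fraction digits equals $t$. Their idea is to work with the slow map and its infinite invariant measure, to iterate the transfer operator on an explicit invariant cone of densities, and to link the outcome to exactness by Lin's criterion. We do this for $P$, with the cone of mixtures of exponential densities. On this cone the transfer operator acts as a Markov chain of $n$ particles on the line. The chain is a form of the evolution of distortion vectors used in \cite{Ker,AGY,Fou}. For $n=2$ it makes a transposition at time $t$ with probability equal to the Lebesgue measure of $\mathcal C_t$.

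In Section \ref{sec:pairs} we show that the particles travel in pairs. While the pairs are far apart, each runs its own Euclidean algorithm, and two copies of the system can be coupled by one large digit per pair (Section \ref{sec:sep}). The difficulty is that pairs overtake one another, which can magnify their delays. In Section \ref{sec:pass} we show, by induction on the number of pairs, that such encounters are rare and that the passage times over a distance $H$ still fluctuate only by $O(H)$. The infinite invariant measure is what drives this induction. The results above are then proved in Sections \ref{sec:proof} and \ref{sec:appl}.

\section{Exponential densities, particles, and the Euclidean algorithm}

Throughout, $n=2m$ is even. The letters $c,C$ denote positive constants which may change from line to line. They depend only on $n$ and on parameters which have been fixed, and never on initial conditions. What we prove for $n$ particles applies also to any smaller even number.

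\subsection{$P$ in terms of exponential densities}
Since $P(x)$ does not depend on the order of the coordinates, we regard $P$ as a map of the cone $\mathcal X$ of increasingly ordered vectors. This does not affect exactness. Let $d\mu:=\prod_h dx_h/x_h$, and let $\hat P$ be the transfer operator of $P$ on $L_1(\mu)$. Lin's criterion \cite{Lin} says that $P$ is exact if and only if $\|\hat P^tf\|_1\to0$ whenever $\mu(f)=0$.

For $q\in\mathcal X$, let $f_q$ be the $\mu$-density of the ordered tuple formed by independent exponential variables with rates $q_1,\ldots,q_n$. For a measure $\nu$, put $f_\nu:=\int f_q\,d\nu(q)$. For a permutation $\sigma$, put
\begin{equation}\label{chain}
q^\sigma_h:=q_{\sigma(1)}+\dots+q_{\sigma(h)},\qquad p_\sigma(q):=\prod_{h}q_h/q^\sigma_h .
\end{equation}
Let $Q=(Q_t)$ be the Markov chain which moves from $q$ to $q^\sigma$ with probability $p_\sigma(q)$. The following lemma expresses the known self-duality of $P$ and invariance of $\mu$ (cf.\ \cite{Mer}).

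\begin{lem}\label{dual}
A point $x$ with density $f_q$ and the chain started at $q$ can be realised together so that, given the first $t$ permutations, $P^tx$ has density $f_{Q_t}$. Moreover,
\[
\hat P^tf_q=\E_q f_{Q_t}\quad\text{and}\quad \hat P^tg(y)=\E_y\,g(Q_t)\quad\text{for }g\ge0 .
\]
\end{lem}
\begin{proof}
On $\{x_{\sigma(1)}>\dots>x_{\sigma(n)}\}$ put $x'_h:=x_{\sigma(h)}-x_{\sigma(h+1)}$ and $x_n':=x_{\sigma(n)}$. This is a unimodular bijection onto $\R_+^n$, and $\sum q_hx_h=\sum q^\sigma_hx_h'$. Hence this ordering has probability $p_\sigma(q)$, and given it, the $x_h'$ are independent exponentials with rates $q_h^\sigma$. Now iterate. For the last formula, note that the preimages of $y$ are the points $y^\sigma$, and that $y\mapsto y^\sigma$ has $\mu$-Jacobian $p_\sigma(y)$.
\end{proof}

\subsection{$P$ in terms of particles}
We view the numbers $z_h:=\log q_h$ as particles. They move upwards, by rules which are translation invariant. Particles $2i-1$ and $2i$ form the $i$-th \emph{pair}. Its \emph{position} is $z_{2i-1}$, its \emph{span} is the interval $(z_{2i-1},z_{2i})$, its \emph{width} is the length of the span, and its \emph{ratio} is $q_{2i}/q_{2i-1}$. We say that $\sigma$ \emph{breaks cut $h$} if it does not preserve $\{1,\ldots,h\}$.

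We also need more general processes. At each step of these, some disjoint blocks of consecutive pairs, chosen according to the past, are \emph{active}. Each active block replaces its own coordinates by their partial sums along a random permutation of the block. All other particles rest, and the order of the particles is required to be preserved. Put $r_h:=q_h/q_{h+1}$ if $h$ and $h+1$ belong to the same active block, and $r_h:=0$ otherwise. The following is immediate.
\begin{itemize}
\item[(D)] A break of cut $h$ carries $z_h$ at least to the former value of $z_{h+1}$. Each step multiplies $q_{h+1}$ by at least $1+r_h$, and by at most $1+(n-1)r_h$ if cut $h+1$ is not broken.
\end{itemize}
If the blocks move independently according to \eqref{chain}, then given the past we also have the following.
\begin{itemize}
\item[(A)] The overall permutation is the identity with probability at least $1/n!$. Cut $h$ is broken with probability at most $n^2r_h$. The particle $z_h$ advances by $v$ or more with probability at most $n^3e^{-v}$.
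\item[(B$_h$)] The overall permutation is the transposition $(h,h+1)$ with probability at least $r_h/n!$.
\end{itemize}
The lower bounds are read off from \eqref{chain}. For the upper bounds, note that an index $h''$ precedes an index $h'$ of its block with probability $q_{h'}/(q_{h'}+q_{h''})$. A break needs this for some $h'\le h<h''$, and an advance by $v>\log n$ needs it with $q_{h''}\ge e^vq_h/n$.

Call a process \emph{admissible beyond $u$} if it satisfies (A), and satisfies (B$_h$) for odd $h$ whenever $z_{h+1}\ge u$. To \emph{suppress} cut $h$ means to replace every outcome which breaks it by the identity. This preserves (A) and all (B$_{h'}$) with $h'\ne h$. By (A), for each finite path of the suppressed process we have
\begin{equation}\label{tilt}
\Prob(\text{path})\ge \exp\Bigl(-C\sum r_h\Bigr)\,\Prob_{\rm suppressed}(\text{path}),
\end{equation}
where the sum is over the steps at which suppression is in force.

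\begin{lem}\label{push}
Suppose that {\rm(B$_h$)} holds whenever $z_{h+1}\ge u$. The probability that $z_{h+1}$ crosses $[u,u+R]$ during a period in which neither cut $h$ nor cut $h+1$ is broken is at most $Ce^{-cR}$.
\end{lem}
\begin{proof}
On this event, $z_{h+1}\le u+\log n$ at the first time it exceeds $u$. From that time on, $\exp(z_{h+1}/(n\cdot n!))$, killed at the first break of either cut, is a supermartingale by (D) and (B$_h$).
\end{proof}

\begin{lem}\label{compare}
Suppose that all pairs are active, and that the blocks move independently according to \eqref{chain} and are at least $\ell$ apart. For $t$ steps, or until these hypotheses fail, the process can be coupled with $Q$, started at the same point, so that with probability at least $1-Ct^2e^{-\ell}$ each particle of $Q$ exceeds its counterpart by an amount in $[0,nte^{-\ell}]$.
\end{lem}
\begin{proof}
While both use the same permutations, each step increases the largest discrepancy by at most $ne^{-\ell}$. The orders which a step of $Q$ induces on the blocks are independent, each with the law \eqref{chain} of its block, and a cut between blocks is broken with probability $O(e^{-\ell})$. So at each step the two laws differ by $O(te^{-\ell})$ in total variation.
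\end{proof}

\subsection{Elementary theory of a single pair}
Let $n=2$ and $q_2=(1+\xi)q_1$, with $\xi\in[0,1]$. The number $a$ of steps up to and including the next transposition will be called a \emph{digit}. It satisfies
\begin{equation}\label{digit}
\Prob(a\ge r)=\frac{1+\xi}{r+\xi}\qquad(r=1,2,\ldots).
\end{equation}
At the last of these steps the position increases by $\log(a+\xi)$, and $\xi$ is replaced by $1/(a+\xi)$. This is the Brod\'en--Borel--L\'evy formula, so for $\xi=0$ the digits are distributed as those of a uniform random number. Formula \eqref{digit} remains valid for $\xi>1$.

The transition operator $\mathcal U$ of $\xi$ is the transfer operator of the Gauss map for the Gauss measure $m_{\mathfrak g}$. We use the classical fact that $\|\mathcal U^tg-m_{\mathfrak g}(g)\|_\infty\le Ce^{-ct}\|g\|_{\rm Lip}$ (see \cite[Chapter 2]{IK}). For $y\ge2$ put
\[
g_y(\xi):=\E\min(a,y),\qquad g(\xi):=\E\log(a+\xi),\qquad v_y:=m_{\mathfrak g}(g_y)/m_{\mathfrak g}(g).
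\]
Then $v_y$ increases with $y$ and is asymptotic to a positive multiple of $\log y$.

\begin{lem}\label{free}
Start a single pair with ratio at most $2$, and stop it once its position $z(t)$ has advanced by at least $L\ge1$.
\begin{enumerate}
\item The overshoot exceeds $K$ with probability at most $Ce^{-K}$.
\item The sum $X$ of the digits truncated at $y$ satisfies $\E X=v_yL+O(\log y)$ and $\E X^2\le C(Ly+L^2\log^2y)$.
\item If $y\ge L^2$, the stopping time is at least $y$ with probability at most $CL/y$.
\item For each $\beta>0$ there is $\epsilon\in(0,1)$ with the following property. If $S$ is large and $L=\epsilon S$, then with probability at least $1-\beta$ the ratio stays below $\beta S$, and $t-v_Sz(t)$ stays within $\beta S$ of its initial value.
\end{enumerate}
Also, $\sum_t\hat P^tf_{(w,w)}\le2$ for every $w>0$.
\end{lem}
\begin{proof}
Two consecutive digits advance the position by at least $\log2$, so there are $O(L)$ digits, and summing \eqref{digit} gives (1). The function $g_y-v_yg$ has mean zero and Lipschitz norm $O(\log y)$. Hence it equals $\psi-\mathcal U\psi$ with $\|\psi\|_\infty=O(\log y)$. Therefore
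\[
\sum\min(a,y)-v_yz+\psi(\xi),
\]
indexed by the number of digits, is a martingale whose increments have conditional variance $O(y)$. This gives (2). Some digit exceeds $y$ with probability $O(L/y)$. Together with the inequalities of Chebyshev and Doob, this gives (3) and (4).

For the last assertion we may take $w=1$. We have $f_{(1,1)}(q)=2q_1q_2e^{-q_1-q_2}\le2\int_{q_2}^{q_1+q_2}se^{-s}ds$. These integrals telescope along each path of $Q$, so Lemma \ref{dual} applies.
\end{proof}

\section{The particles travel in pairs}\label{sec:pairs}

\begin{prop}\label{span}
There are $c,C>0$ with the following property. Let $L,R\ge1$, and consider a process, admissible beyond $u$, whose initial spans cover a length of at most $cR$ of $[u,\infty)$. Then the probability that some span ever meets $[u,u+L]$ in an interval of length at least $R$ is at most $CLe^{-cR}$.
\end{prop}
\begin{proof}
Call $E\subset\R$ \emph{$(\eta,R)$-thin at $u$} if $|E\cap[u,u+s]|\le\eta s$ for all $s\ge R$. Let $\Omega_i^K$ be the union, over all times, of those spans of the pairs $i,\ldots,m$ which have width at least $K$. By a union bound, the proposition follows from the case $i=1$, $\eta=1/2$ of the following claim.

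\smallskip
\emph{For each $\eta\in(0,1)$ there are $\theta,K,c>0$ such that, for all $u,R$ and all processes admissible beyond $u$, if the union of the initial spans of the pairs $i,\ldots,m$ is $(\theta,R)$-thin at $u$, then $\Omega_i^K$ is $(\eta,R)$-thin at $u$ with probability at least $1-c^{-1}e^{-cR}$.}
\smallskip

We use downward induction, the case $i=m+1$ being empty. Let $u=0$. By summing over $R,2R,4R,\ldots$ and renaming $\eta$, it suffices to show for large $R$ that $|\Omega_i^K\cap[0,R]|\le30\eta R$ outside an event of exponentially small probability. Write $y:=z_{2i}$, $a:=z_{2i+1}$, $b:=z_{2i+2}$, and $\bar z:=\max(z,0)$. For $i=m$, everything which concerns $a$, $b$ or cut $2i$ is to be omitted.

Let $\theta_1,K_1$ be given by the claim for $i+1$ and $1/4$, and put $\theta_2:=\min(\theta_1/2,1/5)$. Let $\theta\le\eta$ and $K'$ be given by the claim for $i+1$ and $\eta\theta_2/2$. Outside an exponentially small event, $E:=\Omega_{i+1}^{K'}\cap[0,\infty)$ is $(\eta\theta_2/2,R)$-thin at $0$. Call $p\in[0,R]$ \emph{clear} if $|E\cap J|\le\theta_2|J|$ for every interval $J\ni p$. By the Hardy--Littlewood maximal inequality, the points which are not clear then have measure at most $2\eta R$.

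\emph{Step 1: long jumps of $y$.} Fix a large integer $B\ge4K'+n$. A \emph{leap} is a step in which $\bar y$ advances by some $v\ge B$. By (D), a leap breaks cut $2i$, so pair $i+1$ is active and the interval covered by the leap contains $\bar a$. Call the leap \emph{exceptional} if this interval meets $[0,R]$ and $\bar b-\bar a\le v/4$ before the step. Every leap which covers a clear point is exceptional. Indeed, either $b-a<K'$, or $(\bar a,\bar b)\subset E$ and so $\bar b-\bar a\le(v+\bar b-\bar a)/5$.

For integers $v\ge B$ and $d\ge0$, consider the steps at which pair $i+1$ is active, $\bar a\in[d,d+1)$ and $\bar b-\bar a\le(v+1)/4$. Each of them increases $e^b$ by at least $e^a$, so the sum of $e^a$ over them is at most $Ce^{d+v/4}$. At each, a leap of length at least $v$ has conditional probability at most $n^3e^{a-\bar a-v}$, by (A). These probabilities thus add up to at most $Ce^{-3v/4}$. Only $d\le R+v+1$ is relevant. By the usual exponential supermartingale, the total length $Z$ of the exceptional leaps satisfies
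\[
\E e^{Z/2}\le\exp\Bigl(C\sum_{v\ge B}(R+v)e^{-v/4}\Bigr)\le Ce^{\eta R/4},
\]
provided that $B$ is large. Hence $Z\le\eta R$ outside an exponentially small event.

\emph{Step 2: breaking cut $2i-1$.} Fix $R_1\ge B+2mK'/\theta_1$ so large that the claim for $i+1$ and $1/4$ fails at $R_1$ with probability at most $1/4$. Call a time \emph{ready} if $y\ge0$ and the union of the present spans of the pairs above $i$ is $(\theta_1,R_1)$-thin at $y$. A \emph{trial} starts at a ready time, say with $y=p$. It \emph{succeeds} if $y$ stays in $[p,p+K_2]$ until the beginning of the next step which breaks cut $2i-1$, or forever if there is no such step. We show that, for a suitable $K_2\ge B$, the conditional probability of success is at least some $\rho>0$.

Suppress cut $2i$ from the start of the trial. By Lemma \ref{push}, success then has probability at least $3/4$ if $K_2$ is large. By the induction hypothesis, with probability at least $3/4$ we have $b-a\le(a-p)/3+R_1+K_1$ at all later times. In that case (D) shows that pair $i+1$ makes at most $Ce^{d/3}$ active steps with $a-p\in[d,d+1)$. If both events occur, the sum of $r_{2i}$ over the trial is at most $C\sum_de^{d/3+K_2-d}\le C$. Now \eqref{tilt} provides $\rho$.

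\emph{Step 3: conclusion.} Start a trial at the first ready time. Start each further one at the first ready time at which $y$ exceeds the previous starting point by more than $K_2$. Each trial is then decided before the next begins. Call a point $p>y(0)$ \emph{usable} if it is clear, is reached by $y$, and is not covered by an exceptional leap. When $y$ first reaches such a point we have $y\le p+B$, and this time is ready by the choice of $R_1$. So each usable point is within $K_2$ of the starting point of a trial.

Choose $M$ with $(1-\rho)^M\le\eta$, and divide $[0,R]$ into segments of length $K_3:=4K_2(M+5)$ and a remainder. Call a segment \emph{missed} if $y$ crosses it and cut $2i-1$ is not broken at any step which begins with $y$ in it. A missed segment of which at least half is usable contains the ranges $[p,p+K_2]$ of $M$ successive trials, and its first $M$ trials all fail. The latter event has conditional probability at most $\eta$ when $y$ reaches the segment, and is decided when $y$ leaves it. By Chernoff's bound, such segments have total length at most $2\eta R$ outside an exponentially small event. The other missed segments have total length at most $2(2\eta R+Z)\le6\eta R$.

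By (D), a segment which lies above $y(0)$ and inside some span of pair $i$ is missed. Below $y(0)$, all spans of pair $i$ lie in the initial one. Hence the spans of pair $i$ of width at least $2K_3$ cover at most $\theta R+24\eta R+CK_3$ of $[0,R]$. This gives the claim with $K:=\max(K',2K_3)$.
\end{proof}

\section{Well separated pairs}\label{sec:sep}

In this section there are $k\ge2$ pairs and $S$ is large. The \emph{phase} of a pair with position $z$ at time $t$ is $t-v_Sz$. By \emph{$(S,\kappa)$-data} we mean a starting time and a starting state for each pair, such that the times lie in $[-S,S]$, the positions lie in $[-S/v_S,S/v_S]$, the ratios are at most $S$, and the phase of pair $i$ exceeds that of pair $i+1$ by at least $\kappa S$.

\begin{lem}\label{steer}
Let $\kappa>0$ and $0<\beta<1/(100m)$. There are $c=c(\kappa,\beta)>0$ and, for each large $S$, a time $t_*\le Sv_S$ with the following property. If the pairs run independently from any $(S,\kappa)$-data, then there is an event $G$ of probability at least $c$, determined by the history up to $t_*$ and independent coin tosses, such that the following hold.
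\begin{enumerate}
\item On $G$, up to time $t_*$, the pairs which have started have ratios at most $CS$ and are at least $\sqrt S$ apart.
\item On $G$, at all times in $[t_*-cS\log S,t_*]$, the ratios are at most $\beta S$, the positions lie in $[cS,S]$, and consecutive positions differ by between $8S/v_S$ and $12S/v_S$. At time $t_*$ all positions are within $CS/v_S$ of $t_*/v_S$.
\item The law $\nu$ of the state at time $t_*$, given $G$, satisfies $f_\nu\le CS^{-k}$.
\item If $\nu'$ arises from other $(S,\kappa)$-data, then $\|f_\nu-f_{\nu'}\|_1\le C\beta$.
\end{enumerate}
Here $C$ depends only on $n$.
\end{lem}
\begin{proof}
Put $v:=v_S$ and $\beta':=\min(\beta,\kappa/12)$, and take $\epsilon$ from Lemma \ref{free}(4) for $\beta'$. Let $U:=\epsilon S/(k+3)$ and $t_*:=\lfloor(k+2)vU\rfloor$, and let $K=K(n)$ be large. A \emph{target} for pair $i$ is a point $(p,r)\in K\Z\times\Z$ with
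\[
iU\le p\le(i+\tfrac12)U,\qquad 0\le r-vp-10(k+1-i)S\le S .
\]
For a given target, consider the following behaviour of pair $i$. It makes a transposition within $\beta'S$ steps. It then obeys Lemma \ref{free}(4) until it passes $p-\log S$, which it overshoots by less than $K/2$. Its next digit ends exactly at time $r$.

That digit has a prescribed value in $[6S,(10k+5)S]$. So by \eqref{digit} this behaviour has probability at least $c'S^{-2}$, where $c'=c'(\beta')>0$, and it leaves the pair with position in $[p,p+K)$ and ratio at most $2$. For different targets these events are disjoint. By coin tosses we thin each of them to probability exactly $c'S^{-2}$. The number of targets is of order $\epsilon S^2$. Hence the event $G_0$ that every pair realises one of its thinned events has probability bounded below, and given $G_0$ the targets are independent and uniformly distributed.

Let $G\subset G_0$ be the event that each pair also obeys Lemma \ref{free}(4) from its time $r$ until $t_*$. A pair which does so cannot have advanced by $\epsilon S$, so $\Prob(G\mid G_0)\ge1-k\beta$.

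Since $vU/S\to\infty$, the large digit of pair $i$ ends before that of pair $i+1$ begins, and all of them end before time $(k+1)vU$. Thus on $G$ the phase of pair $i$ always exceeds that of pair $i+1$ by at least $\kappa S/2$. At equal times, differences of phases are $v$ times differences of positions. This gives (1) and (2).

A pair which has reached the target $(p,r)$ is in a state $q$ with $f_q\le Cf_{(e^p,e^p)}$. For each $p$ there are about $S$ equally likely values of $r$. By the last assertion of Lemma \ref{free}, given $G_0$ the density associated with this pair at time $t_*$ is therefore at most $C/S$. Taking the product gives (3).

Finally, $P$ is exact for $n=2$ by \cite[Theorem 1.1]{MN}. By Lin's criterion and compactness, $\|\hat P^t(f_q-f_{(e^p,e^p)})\|_1\to0$ uniformly over the states $q$ just considered. Since $t_*-r\to\infty$ and the law of the targets does not depend on the data, the densities obtained from two sets of data, given $G_0$, differ by $o(1)$ in $L_1$. Passing to $G$ costs $O(\beta)$, which gives (4).
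\end{proof}

Let $A_S$ be the set of states in which all ratios are at most $S$ and consecutive positions differ by between $S/v_S$ and $20S/v_S$. The next lemma is where the invariant measure is decisive.

\begin{lem}\label{green}
Let $\epsilon>0$. For large $S$, every state $q$ and every interval $I$ of length $H\ge1$, we have
\[
\E_q\#\{t:Q_t\in A_S,\ z_1(t)\in I\}\le C\,S\log S\,(1+H/S)^\epsilon .
\]
For $k\ge3$ this also holds with $\epsilon=0$.
\end{lem}
\begin{proof}
Fix $H$. Denote the count by $\mathcal N$, and let $u(S)$ be the supremum of $\E_q\mathcal N$ over $q$ and $I$. By (D) we have $\mathcal N\le CS(H+\log S)$, so $u(S)$ is finite. The Markov property gives $\E_q\mathcal N^2\le2u(S)^2$, and shows that in the supremum we may assume $q\in A_S$ and $z_1\in I$.

Let $A\ge40k$ be a large constant. In this proof $C$ is independent of $A$. After a translation, a state in $A_S$ gives $(AS,1/A)$-data. We apply Lemma \ref{steer} with a small $\beta=\beta(n)$, and transfer it to $Q$ by Lemma \ref{compare}. The transfer increases the coordinates by a factor $1+o(1)$, so (3) persists. Thus the law of $Q_{t_*}$ dominates $c_A\nu$, where $\nu$ is a probability measure with $f_\nu\le C(AS)^{-k}$. It follows that $\E_q\mathcal N\le t_*+c_A\E_\nu\mathcal N+(1-c_A)u(S)$, whence
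\begin{equation}\label{escape}
u(S)\le C_AS\log S+\sup\E_\nu\mathcal N,
\end{equation}
the supremum being over the measures $\nu$ and intervals $I$ which arise. Also, each such attempt advances $z_1$ by $c_AAS$ with probability at least $c_A$. So $u(S)\le C_AS\log S$ if $H<AS$.

Now let $H\ge AS$. Realise the chain started from $\nu$ together with a point $x$, as in Lemma \ref{dual}, and write $x^*$ for the ordered vector of the reciprocals of the coordinates of $x$. Choose $K_0=K_0(n)$ such that, given $Q_t$, the logarithmic coordinates of $(P^tx)^*$ are within $K_0$ of those of $Q_t$ with probability at least $99/100$. Let $B_1$ be the set of $x$ for which $x^*$ is within $K_0$ of the support of $\nu$. Let $B_2$ be the corresponding set for $A_S\cap\{z_1\in I\}$.

By the Cauchy--Schwarz inequality, the event $x\notin B_1$ contributes at most $u(S)/7$ to $\E_\nu\mathcal N$. The counted times with $P^tx\notin B_2$ contribute at most $u(S)/100$. By Lemma \ref{dual}, the remainder is at most
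\begin{equation}\label{reverse}
C(AS)^{-k}\sum_t\mu(B_1\cap P^{-t}B_2)=C(AS)^{-k}\int_{B_2}\E_y\#\{t:Q_t\in B_1\}\,d\mu(y).
\end{equation}
The map $x\mapsto x^*$ reflects the particles. So if $\beta$ is small, Lemma \ref{steer}(2) shows that $B_1\subset A_{AS}\cap\{z_1\in J\}$ for an interval $J$ of length $O(AS/\log S)$. In $B_2$, the lowest particle ranges over an interval $I'$ of length $H+O(S/\log S)$, and the $2k-1$ distances between neighbours range over a set of volume $O(S^{k-1}\log S)$.

In these coordinates $\mu$ is Lebesgue measure. Fix the distances and integrate over $I'$. By translation invariance, the result is at most $|J|$ times the expected time spent in $A_{AS}$ with $z_1$ in an interval of length $|I'|+|J|\le2H$. Hence \eqref{reverse} is at most $CA^{1-k}u(AS)$. For $w(S):=u(S)/(S\log S)$, inequality \eqref{escape} now gives
\[
w(S)\le C_A+CA^{2-k}w(AS)\quad\text{if }AS\le H,\qquad w(S)\le C_A\quad\text{otherwise}.
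\]
The lemma follows by iteration, on choosing $A$ with $A^\epsilon\ge2C$, or with $A\ge2C$ if $k\ge3$.
\end{proof}

\section{The passage times of the pairs}\label{sec:pass}

In this section $N$ is a large parameter, and
\[
\ell:=(\log N)^4,\qquad \Lambda:=4n\ell,\qquad W:=(m+1)\Lambda .
\]
We consider systems of $k\le m$ consecutive pairs, which keep their indices from $\{1,\ldots,m\}$. Constants never depend on $N$.

\subsection{Using space as time}
A \emph{schedule at level $L$} consists of an ordered state, in which pair $i$ lies in $[L,L+(i+\frac12)\Lambda]$, and of integer entry times $t_i$ which do not increase with $i$. Pairs with different entry times are required to be more than $\ell$ apart.

The \emph{truncated chain} started from a schedule runs as follows. At time $t$ the pairs with $t_i\le t$ are divided into blocks, wherever the distance between two neighbouring spans exceeds $\ell$. The blocks in which all widths are at most $\ell$ are active, and they move independently according to \eqref{chain}. This process satisfies (A) and all (B$_h$).

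Put $L_j:=L+jW$ and $\tau_i(0):=t_i$. For $j\ge1$, let $\tau_i(j)$ be the first time at which some pair $i'\le i$ has position at least $L_j+i'\Lambda$. An active block has diameter at most $n\ell$. So up to and including time $\tau_i(j)$, pair $i$ lies below $L_j+(i+\frac12)\Lambda$. On the other hand, if $\tau_{i+1}(j)<\tau_i(j)$, then from time $\tau_{i+1}(j)$ on, pair $i+1$ lies above $L_j+(i+1)\Lambda$.

It follows that the times $\tau_i(j)$, with the states of the pairs at these times, form a schedule at level $L_j$, which we call the $j$-th schedule. It also follows that a pair whose time $\tau_i(j)$ has come never shares a block with one whose time has not. Generate the steps by independent exponential variables, one for each particle and time. The $j$-th schedule is determined by the variables which each pair uses before its time $\tau_i(j)$, and the others remain independent. Thus, \emph{given the motion of each pair up to its time $\tau_i(j)$, the subsequent motion is the truncated chain started from the $j$-th schedule}. In particular, the schedules form a Markov chain. If some $\tau_i(j)$ is infinite we say that this chain has \emph{died}, and all counts below stop there.

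The passage from the $j$-th schedule to the next is called \emph{window $j$}. It takes place in $[L_j,L_{j+2}]$. We use the following terms for a schedule at level $L$.
\begin{itemize}
\item It is \emph{tame} if all widths are at most $\sqrt{\log N}$.
\item It is \emph{clean} if each pair $i$ has ratio at most $2$ and position in $L+i\Lambda+[0,\log^2N]$.
\item Its \emph{spread} is $\max t_i-\min t_i$.
\item Its \emph{separation} is $\min_i(t_i-t_{i+1})$ if it is clean, and $0$ otherwise. Here $\min\emptyset=\infty$. The separation of the $j$-th schedule is denoted by $s_j$.
\end{itemize}

\begin{lem}\label{basic}
\begin{enumerate}
\item Let $1\le R\le\ell$. From any schedule, with probability at least $1-CWe^{-cR}$, each pair which enters window $1$ keeps width below $R$ in it and passes it in at most $CWe^R$ steps. From a tame schedule the same holds for window $0$, provided that $R\ge C\sqrt{\log N}$.
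\item From any schedule, with probability $1-o(1)$ the next schedule is tame or the chain dies.
\item Start from a tame schedule of spread at most $N^2$. From the last entry time until the lowest particle passes $L+N^2$, the truncated chain can be coupled with $Q$ so that, with probability at least $1-N^{-10}$, corresponding particles stay within $1/N$ of each other.
\end{enumerate}
\end{lem}
\begin{proof}
All initial spans lie below $L_1$, so (1) and (2) follow from Proposition \ref{span} and (D). For (3), use the proposition first with $R=\log^2N$. It shows that, with probability $1-o(N^{-10})$, the lowest particle passes $L+N^2$ within $t:=\exp(2\log^2N)$ steps of the first entry. In this time no particle advances by more than $Ct$. Using it again with $R=\ell$, we see that no width exceeds $\ell$, except with probability $Cte^{-c\ell}$. Now apply Lemma \ref{compare}.
\end{proof}

\subsection{The effect of overtaking}

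\begin{lem}\label{cross}
For each $\delta>0$ there is $\alpha\in(0,1/2]$ with the following property. Let $N^\delta\le s\le N$, start from a schedule of separation at least $s$, and put $Y:=\max_i(\tau_i(2)-\tau_i(0))$. Then
\[
\Prob(Y\ge y)\le C\,\frac Ws\Bigl(\frac sy\Bigr)^{\alpha}\qquad\text{for }s\le y\le N^2 .
\]
\end{lem}
\begin{proof}
Say that pair $i$ is \emph{inside} from time $\tau_i(0)$ until $\tau_i(2)$. If $Y\ge s$, there is a first moment at which some pair has been inside for $\lfloor s/2\rfloor$ steps without leaving. Up to then each pair has been alone inside. So this moment occurs with probability at most $CW/s$, by Lemma \ref{free}(3), and the pair then has ratio at most $s$. It suffices to show that, conditionally on this, $Y\le Ce^{3mR}s$ except with probability $Ce^{-cR}$, for each $1\le R\le\log N$. We call events of probability $Ce^{-cR}$ negligible. They include events of probability $N^{-c}$.

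Suppose that exactly one pair is inside, with ratio at most $G$, where $s\le G\le N^C$. By \eqref{digit} and Lemma \ref{free}(3), up to a negligible event it would on its own leave within $e^RG$ steps. If it leaves before the next entry, then up to a negligible event all remaining pairs pass alone, in fewer than $s$ steps each. Otherwise its ratio at the next entry is at most $G':=2e^RG$. We claim that then, up to a negligible event, the upper pair leaves within $N^{\delta/2}$ steps, and meanwhile the ratio of the lower pair stays below $e^{2R}G'$. No third pair enters in so short a time. So the lemma follows by applying this argument at most $m$ times.

To prove the claim, number the four particles $z_1,\ldots,z_4$, let $(a,b)$ be the span of the upper pair at the entry, and put $R':=\frac\delta4\log N$. We stop when the upper pair leaves. Up to negligible events, the following three statements hold.

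(i) No particle $z_{h+1}$ advances by $R'/2$ in a period without breaks of cuts $h$ and $h+1$. This is Lemma \ref{push} and a union bound. By (D), it implies that $z_2-z_1\le R'$ until cut $2$ is first broken. After that, $z_3-z_2\le R'$ as long as cut $3$ has not been broken. Also, $z_4-z_3\le\log G'+R'$ until cut $3$ is first broken, and $z_4-z_3\le R'$ afterwards.

(ii) Cut $2$ is not broken while $z_1<a-R$. Indeed, before its first break, Lemma \ref{push} allows us to assume for each $d=R,R+1,\ldots$ that $z_2-z_1\le d/4$ while $z_1\in[a-d-1,a-d)$. There are then at most $Ce^{d/4}$ such steps, and each breaks cut $2$ with probability at most $Ce^{-3d/4}$.

(iii) No span contains $(b,b+R)$, and no span lying above $b$ has width $R'$ or more. This is Proposition \ref{span} with $u=b$.

Together these show that the lower span always has width at most $R'$ or lies in $[a-R,b+R]$. This gives the bound on its ratio, and shows that both pairs remain active. By (i), at each step some two neighbouring particles are within $R'$ of each other, so that one particle advances by at least $e^{-R'}/2$. All four stay in an interval of length $3W$. Hence the upper pair leaves within $CWN^{\delta/4}\le N^{\delta/2}$ steps.
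\end{proof}

\subsection{Encounters are rare}

\begin{prop}\label{main}
For each $k\le m$, the following hold for systems of $k$ pairs.
\begin{itemize}
\item[(I$_k$)] For each $\epsilon>0$ there is $C$ such that, for large $N$, for $N^\epsilon\le S\le H\le N$ and for every initial schedule,
\[
W\cdot\E\#\{0\le j\le H/W:s_j\le S\}\le CS(H/S)^\epsilon .
\]
\item[(II$_k$)] For all $\delta_0,\rho>0$ there is $M$ such that, for large $N$, for $N^{\delta_0}\le H\le N$ and for every tame initial schedule, with probability at least $1-\rho$,
\[
|\tau_i(j)-\tau_i(0)-v_HjW|\le MH\quad\text{for all $i$ and all }j\le H/W .
\]
\end{itemize}
\end{prop}

Statement (I$_1$) follows from Proposition \ref{span}. Indeed, a single pair passes $L_j+i\Lambda$ by a transposition, so each schedule after the initial one is clean except with probability $Ce^{-c\log^2N}$. The proposition therefore follows from the next two lemmas.

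\begin{lem}
Statement {\rm(I$_k$)} implies {\rm(II$_k$)}.
\end{lem}
\begin{proof}
Let $\delta$ be a small multiple of $\delta_0$, and consider the windows $j<H/W$. Call window $j$ \emph{crowded} if $j=0$ or $s_{j-1}<N^\delta$. By (I$_k$), the expected number of crowded windows is $O(N^{2\delta})$. Apply Lemma \ref{basic}(1), with $R=\frac{\delta_0}4\log N$, to each of them. If $\delta$ is small enough, we find that with probability $1-o(1)$ their passage times add up to at most $H$.

For any other window $j$, put $s:=\min(s_{j-1},H)$, and let $Y$ be the variable of Lemma \ref{cross} for the $(j-1)$-th schedule. Call the window \emph{delayed} if $Y\ge s$, and \emph{normal} otherwise. Grouping the values of $s$ dyadically and using (I$_k$) with $\epsilon=\min(\delta,\alpha/2)$, we obtain
\begin{equation}\label{sum}
\E\sum_{j\text{ not crowded}}\frac Ws\Bigl(\frac sH\Bigr)^\alpha\le C .
\end{equation}
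By Lemma \ref{cross}, the expected number of delayed windows is thus $O(\sqrt H)$. Integrating the tail bound of that lemma, we also get for fixed $M\ge1$ that
\[
\E\sum_{j\text{ delayed}}\min\Bigl(\frac Y{MH},1\Bigr)\le CM^{-\alpha}.
\]
So the delayed windows take a total time of at most $MH$, except with probability $CM^{-\alpha}$.

Now fix $i$. If the $j$-th schedule is clean, let pair $i$ run alone through window $j$, using the same exponential variables as in the truncated chain, and let $X_j$ be the sum of its digits truncated at $H$. Otherwise put $X_j:=v_HW$. By Lemma \ref{free}(2), given the earlier windows, $X_j$ has mean $v_HW+O(\log^3N)=v_HW+O(W)$ and second moment $O(WH)$. By Doob's inequality, all partial sums of $X_j-v_HW$ are $O(MH)$, except with probability $CM^{-2}$.

If window $j$ is normal, the pairs pass windows $j-1$ and $j$ alone, with digits below $H$. By Lemma \ref{free}(1), with probability $1-o(1)$ all normal windows start from clean schedules, and then $X_j=\tau_i(j+1)-\tau_i(j)$ for each of them.

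It remains to discard the other terms $X_j$. Their sum over the crowded windows has expectation $o(H)$. By the Cauchy--Schwarz inequality and \eqref{sum}, their sum over the delayed windows has expectation at most
\[
C\,\E\sum_{j\text{ not crowded}}(WH\cdot W/s)^{1/2}\le CH .
\]
Markov's inequality and a large choice of $M$ finish the proof.
\end{proof}

\begin{lem}
Let $k\ge2$. If {\rm(I$_{k'}$)} and {\rm(II$_{k'}$)} hold for all $k'<k$, then {\rm(I$_k$)} holds.
\end{lem}
\begin{proof}
Let $\gamma$ be a small multiple of $\epsilon$. We divide the windows into episodes and waiting periods. We wait for a tame schedule, run an episode from it, wait for a tame schedule again, and so on, until the index exceeds $H/W$ or the chain dies. By Lemma \ref{basic}(2), each waiting period has bounded expected length.

Let $D$ be the spread at the start of an episode. If $D<N^\gamma$, the episode is \emph{short} and consists of two windows. Otherwise it is \emph{long}. In that case choose $i$ with $t_i-t_{i+1}\ge D/k$, and divide the pairs into two groups between $i$ and $i+1$. The episode lasts for $\lfloor\kappa\min(D,H)/W\rfloor$ windows, except that it is interrupted after the first window $j$ with
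\[
\tau_i(j)-\tau_{i+1}(j+1)<D/(2k).
\]
In each window before such a one, the upper group leaves before the lower group enters. So until then the two groups evolve as independent smaller systems. By (II$_{k'}$), we can fix $\kappa\in(0,1)$ such that, with probability at least $3/4$, the episode is completed without interruption and the spread stays below $2D$.

\emph{Step 1: the number of long episodes.} Only boundedly many episodes with $D\ge H$ can be completed, so their expected number is bounded. We claim that, for each power $\Delta$ of $2$,
\begin{equation}\label{episodes}
\E\#\{\text{long episodes with }\Delta\le D<\min(2\Delta,H)\}\le C(H/\Delta)^\gamma .
\end{equation}
In each such episode, mark the first schedule of its second half, before any interruption, which has separation at least $\kappa'D$ and spread at most $2D$, if there is one. If $\kappa'$ is small, then (I$_{k'}$) for the two groups and Markov's inequality show that a mark is made with conditional probability at least $1/2$. So it suffices to count marks.

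After a translation, a marked schedule gives $(4\Delta,\kappa'/8)$-data. By Lemma \ref{steer}, with conditional probability at least $c$ the truncated chain then spends $c\Delta\log\Delta$ steps in the part of $A_{4\Delta}$ described in item (2) of that lemma, within distance $4\Delta$ of the marked level. The marked levels are at least $\kappa\Delta/3$ apart, so each step is counted for boundedly many marks.

Now apply Lemma \ref{basic}(3) at the first mark. If the coupling succeeds, then at all the counted steps $Q$ lies in $A_{4\Delta}$, with its lowest particle in a fixed interval of length $6H$. In any case there are only $O(N^2)$ such steps, by (D). Hence Lemma \ref{green} bounds their expected number by $C\Delta\log\Delta\,(H/\Delta)^\gamma$, which gives \eqref{episodes}.

\emph{Step 2: the number of short episodes.} Let a short episode start at level $L$. Suppress the cut within the lowest pair for the first $\lceil2N^\gamma\rceil$ steps after this pair enters. During these steps the lowest particle does not move, and each active step increases the ratio of its pair by at least $1$. So the factor in \eqref{tilt} is at least $N^{-C_1\gamma}$, where $C_1$ depends only on $n$.

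The suppressed process is admissible beyond $L+2W$. Indeed, if during the suppression the second lowest particle is above $L+2W$, then its pair has width greater than $\ell$ and is inactive. By Proposition \ref{span}, with probability $1-o(1)$ the episode therefore ends in death or in a tame schedule. In the latter case no width has exceeded $\ell$ during the episode, since such a pair would never have moved again. By Lemma \ref{push}, with probability $1-o(1)$ the top pair keeps width $O(\sqrt{\log N})$, and so passes both windows in $N^{o(1)}$ steps. The lowest pair needs at least $2N^\gamma$ steps, so the final spread exceeds $N^\gamma$.

Thus, under the original law, with conditional probability at least $\frac12N^{-C_1\gamma}$ a short episode is the last episode or is followed at once by a long one. By Step 1, the expected number of all episodes is therefore $O(N^{(C_1+1)\gamma})$.

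\emph{Step 3: conclusion.} We estimate the contributions to the left side of (I$_k$). Short episodes and waiting periods contribute $O(WN^{(C_1+1)\gamma})$, which is at most $N^\epsilon\le S$ if $\gamma$ is small. A long episode with $D\le2kS$ contributes at most $\min(D,H)$. By Step 1, these episodes together contribute $O(S(H/S)^\gamma)$.

In a long episode with $D>2kS$, the entry times of the two groups differ by more than $S$. So $s_j\le S$ is possible only if one of the groups has separation at most $S$. By (I$_{k'}$), such an episode contributes $O(S(H/S)^\gamma)$ in conditional expectation. By Step 1, the expected number of these episodes is $O((H/S)^\gamma)$. Taking $2\gamma\le\epsilon$, we obtain (I$_k$).
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec:proof}

\begin{proof}
By \cite{MN} we may assume that $m\ge2$. As in the usual proofs of zero--two laws, put
\[
d:=\sup_{q,q'}\ \lim_{t\to\infty}\|\hat P^t(f_q-f_{q'})\|_1 .
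\]
The limit exists because the norms do not increase. We show that $d=0$. Fix a small $\beta>0$ and two states $q,q'$. For large $N$, both are tame schedules at a common level $L$, with all entry times equal to $0$. The constants below do not depend on $q$ and $q'$.

Apply (I$_m$) with $\epsilon=1/2$, $H=N$ and $S=\kappa N$. If $\kappa$ is small, then by averaging there is one index $j\le N/W$ such that, for both initial states, the event $s_j\le\kappa N$ has probability at most $1/4$. Apply also (II$_m$) with $\rho=1/4$, and shift time by $\lfloor v_NjW\rfloor$ and space by $L_j$. For each of the two initial states, with probability at least $1/2$ the $j$-th schedule then gives $(2MN,\kappa/(4M))$-data.

We now use Lemma \ref{steer}, and return to the chain $Q$ by Lemma \ref{basic}(3). We obtain a time $t$, a constant $c=c(\beta)>0$ and probability measures $\nu,\nu'$ with $\|f_\nu-f_{\nu'}\|_1\le C\beta$, such that the laws of $Q_t$ started from $q$ and $q'$ dominate $c\nu$ and $c\nu'$ respectively. Here $C$ depends only on $n$. By Lemma \ref{dual}, there are probability measures $\omega,\omega'$ with
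\[
\hat P^t(f_q-f_{q'})=c\,(f_\nu-f_{\nu'})+(1-c)(f_\omega-f_{\omega'}).
\]
By dominated convergence, $\lim_r\|\hat P^r(f_\omega-f_{\omega'})\|_1\le d$. Hence $d\le cC\beta+(1-c)d$, that is, $d\le C\beta$. Since $\beta$ was arbitrary, $d=0$.

By uniqueness of Laplace transforms, a bounded function on $\mathcal X$ whose integral against $f_q\,d\mu$ does not depend on $q$ is constant. So the differences $f_q-f_{q'}$ span a dense subspace of $\{f\in L_1(\mu):\mu(f)=0\}$. Lin's criterion now shows that $P$ is exact.
\end{proof}

\section{Dissipativity, and an application to odd dimensions}\label{sec:appl}

\begin{proof}[Proof of Theorem \ref{thm2}]
The map $T$ is a factor of $P$, and hence exact. For dissipativity we may again work with ordered vectors. Then $T$ preserves the quotient of $\mu$ by scaling, for which the image of $A_S$ has positive finite measure. Let $H\to\infty$ in Lemma \ref{green}, with $k=m\ge3$ and $\epsilon=0$. By Lemma \ref{dual}, we obtain for large $S$ that
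\[
\sum_{t\ge0}\hat T^t\mathbf 1_{A_S}(y)=\E_y\#\{t:Q_t\in A_S\}\le CS\log S\quad\text{for all }y.
\]
So $T$ is not conservative. The conservative part of a measure preserving map is invariant \cite[Section 1.1]{Aar}, and by ergodicity it must be null. Compact subsets of the open simplex have finite invariant measure, so almost every orbit visits each of them only finitely often.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In dimension one $P$ is the identity. In view of Theorem \ref{thm1}, it remains to treat dimension $n+1$, where $n\ge2$ is even. Start the $n$-dimensional chain at $(1,\ldots,1)$. By Proposition \ref{span} and the Borel--Cantelli lemma, almost surely $z_2-z_1\le z_1/2+O(1)$ at all times. By (D), there are then only $O(e^{d/2})$ steps with $z_1\in[d,d+1)$, and so $\sum_te^{-z_1(t)}<\infty$.

Given the first $t$ permutations, the largest coordinate of $P^tx$ has mean at most $ne^{-z_1(t)}$. By stopping just before $\sum_te^{-z_1(t)}$ exceeds a given bound, we see that
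\[
F(x):=\sum_{t\ge0}\max P^tx<\infty\quad\text{for almost every }x\in\R_+^n .
\]
If $w>F(x)$, then along the orbit of $(x,w)\in\R_+^{n+1}$ the $n$ smallest coordinates follow the orbit of $x$, and the largest decreases to $w-F(x)$. The limit of the largest coordinate is thus an invariant function which is not almost everywhere constant.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Aar} J. Aaronson, \emph{An introduction to infinite ergodic theory}, Math. Surveys Monogr. 50, Amer. Math. Soc., 1997.
\bibitem{AGY} A. Avila, S. Gou\"ezel and J.-C. Yoccoz, Exponential mixing for the Teichm\"uller flow, \emph{Publ. Math. IH\'ES} 104 (2006), 143--211.
\bibitem{CN} J. Chaika and A. Nogueira, Ergodic homogeneous multidimensional continued fraction algorithms, arXiv:1302.5008.
\bibitem{Dan} H. E. Daniels, Processes generating permutation expansions, \emph{Biometrika} 49 (1962), 139--149.
\bibitem{Fou} C. Fougeron, Dynamical properties of simplicial systems and continued fraction algorithms, arXiv:2001.01367.
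\bibitem{IK} M. Iosifescu and C. Kraaikamp, \emph{Metrical theory of continued fractions}, Kluwer, 2002.
\bibitem{Ker} S. P. Kerckhoff, Simplicial systems for interval exchange maps and measured foliations, \emph{Ergodic Theory Dynam. Systems} 5 (1985), 257--271.
\bibitem{KS} M. Kesseb\"ohmer and B. O. Stratmann, On the Lebesgue measure of sum-level sets for continued fractions, arXiv:0901.1787.
\bibitem{Lin} M. Lin, Mixing for Markov operators, \emph{Z. Wahrsch. Verw. Gebiete} 19 (1971), 231--242.
\bibitem{Mer} P. Mercat, Computation of invariant densities for continued fraction algorithms, arXiv:2311.10046.
\bibitem{MN} T. Miernowski and A. Nogueira, Exactness of the Euclidean algorithm and of the Rauzy induction on the space of interval exchange transformations, \emph{Ergodic Theory Dynam. Systems} 33 (2013), 221--246.
\bibitem{Nog} A. Nogueira, The three-dimensional Poincar\'e continued fraction algorithm, \emph{Israel J. Math.} 90 (1995), 373--401.
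\bibitem{Par} W. Parry, Ergodic properties of some permutation processes, \emph{Biometrika} 49 (1962), 151--154.
\end{thebibliography}

\end{document}
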